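\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\nm}[1]{\|#1\|}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Cor}{Cor}
\def\I{\mathrm{i}}
\def\E{\mathrm{e}}
\def\D{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal decay of correlations in quantum Hall states on a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

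\begin{document}
\maketitle

\begin{abstract}
A nonzero Hall conductance is expected to limit how fast the correlations of a gapped ground state can decay. Kapustin and Fidkowski suggested that it rules out any decay faster than exponential. We determine the limit for interacting systems with finite-dimensional sites on a torus, when interactions may have rapidly decaying tails and the decay is required to be uniform in the boundary twists. For every even $\sigma\neq0$ we construct gapped spin-one Hamiltonians with Hall conductance $\sigma$ whose interactions and ground state correlations both decay like $\exp(-cr^4/|\sigma|)$ with the distance $r$. This is faster than the Gaussian decay of a Landau level. Conversely, we prove that no system of spins or fermions with integer or fractional Hall conductance $\sigma\ne0$ has correlations decaying like $\exp(-Cr^4/|\sigma|)$, where $C$ depends only on the largest charge of a site. Both the fourth power and the dependence on $\sigma$ are therefore optimal.
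\end{abstract}

\section{Introduction}

\subsection{Correlations in quantum Hall states}

In the ground state of a local Hamiltonian with a spectral gap, the connected correlation $\langle AB\rangle-\langle A\rangle\langle B\rangle$ decays at least exponentially in the distance between the supports of $A$ and $B$ \cite{HK,NS}. Many phases, including topologically ordered ones, contain states in which it vanishes beyond a fixed distance. Such states are the usual starting point for exact solutions.

Phases with a conserved charge and a nonzero Hall conductance appear to be different: no such representative has been found with finitely many states per site. This raises a quantitative question. How fast can correlations decay in a quantum Hall state?

\subsection{Existing results}

For free fermions with translation symmetry, the Fermi projection of a Chern insulator cannot have finite range \cite{CMST,BK}. Bezrukavnikov and Kapustin \cite{BK} showed that it cannot decay superexponentially if the Hamiltonian has finite range, and they raised the possibility that it can if the range is infinite. Gaussian decay occurs for the correlations of a Landau level in the continuum and for the hopping amplitudes of the lattice model in \cite{KM}. We know of no earlier example with finite-dimensional sites whose correlations decay faster than a Gaussian.

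For interacting systems, Kapustin and Fidkowski \cite{KF} proved that commuting projector Hamiltonians have zero Hall conductance. They put forward the conjecture that the same holds whenever all correlations decay faster than any exponential. Further obstructions are known for almost local commuting projectors \cite{ZLB}, for frustration-free systems of free fermions \cite{BDF}, and for states with a strict area law \cite{LLMS}. A quantitative version of the last of these, in terms of an entropic quantity and an entanglement estimator of the conductance, appears in \cite{Yang}. These results do not give a lower bound on the correlations of a general interacting system.

The obstruction of \cite{KF} disappears if the charge of a site is unbounded. Lattice rotor models that bind charges to vortices have a Hall conductance \cite{GM,HC}, and commuting projector versions were found by DeMarco and Wen \cite{DW} and by Thorngren, Preskill and Fidkowski \cite{TPF}. The wave function in \cite{DW} is discontinuous in the rotor angles, so its charge distribution has heavy tails and it is badly suited to truncation.

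\subsection{Contribution of the paper}

We work in the framework of \cite{KF}. The system lives on an $L\times L$ torus, and the Hall conductance $\sigma$ is given by the Chern number of the ground states over the boundary twists. We show that the fastest possible decay, uniformly in $L$ and in the twists, is $\exp(-\Theta(r^4/|\sigma|))$. There are two main results.
\begin{itemize}
\item Theorem~\ref{thm:lower} shows that if $\sigma\ne0$ and $L$ is large, then for some twist there is a correlation of size at least $\exp(-CL^4/|\sigma|)$ at distance $L/32$. It covers spins and fermions and allows degenerate ground states. It assumes neither translation symmetry nor commuting terms.
\item Theorem~\ref{thm:upper} provides, for every even $\sigma\ne 0$, uniformly gapped spin-one Hamiltonians whose interactions and correlations decay like $\exp(-cr^4/|\sigma|)$ at all distances $r$.
\end{itemize}
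Thus the statement conjectured in \cite{KF} fails as soon as interactions have tails, even tails thinner than a Gaussian. It becomes true if the correlations decay faster than $\exp(-ar^4)$ for every $a$. We do not decide whether superexponential decay is possible for interactions of a fixed finite range.

\subsection{Methodology}

The exponent has a simple origin. A Hall conductance prevents the charge fluctuations from having tails thinner than $\exp(-N^2/|\sigma|)$, up to a constant in the exponent. A region of diameter $r$ can hold a charge of order $N=r^2$.

For the lower bound, we show that weak correlations force the ground state projection to be close to a trigonometric polynomial of degree $O(L^2)$ in the twists. A subharmonicity estimate limits how close it can be. The dressed charge in this argument plays the same role as in \cite{BBDF}, but we construct it from regularized reduced density matrices, which makes its error a power of the correlations themselves.

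For the construction, we modify the rotor models above by placing sums of Gaussian translates on the edges. This gives a state with no correlations beyond a fixed distance and with Gaussian charge tails. It can be moved exactly from a coarse lattice to a finer one by a charge-conserving circuit. We truncate that circuit at each scale to the charge that the scale can hold. The result is an entanglement renormalization circuit \cite{Vidal} whose bond dimension grows with the scale; see \cite{LM,CZG} for other work on such circuits in chiral phases.

\subsection{Overview of the paper}

The setting is fixed in \S\ref{sec:setting}, and the lower bound is proved in \S\ref{sec:lower}. The rotor state is the subject of \S\ref{sec:rotor}. Its reduction to spin one is carried out in \S\ref{sec:spin}.

\section{Lattice systems with twists}\label{sec:setting}

Let $\Lambda=(\bbZ/L\bbZ)^2$ with the supremum distance, where $L$ is a multiple of $32$. Each site $x$ has a Hilbert space of dimension at most $d$ and a charge operator $Q_x$ with spectrum in $\bbZ\cap[-q,q]$, where $d\ge2$ and $q\ge1$. We write
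\[
Q_X=\sum_{x\in X}Q_x,\qquad Q(\lambda)=\sum_x\lambda(x)Q_x ,
\]
and $\cA_X$ for the algebra of operators supported in $X$. An operator is \emph{neutral} if it commutes with $Q_\Lambda$. For fermions, $\cA_X$ includes the odd operators, while charges and Hamiltonian terms are even. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line.

Let $\nabla_\mu\lambda(x)=\lambda(x+e_\mu)-\lambda(x)$ for $\mu=1,2$. For $\theta\in\bbR^2$, define a function on the edges by
\[
a^\theta_\mu(x)=\theta_\mu\ \text{ if } x_\mu=-1,\qquad a^\theta_\mu(x)=0\ \text{ otherwise}.
\]
Call a set \emph{small} if its diameter is at most $L/4$. On the smallest rectangle containing a small set we have $a^\theta=\nabla\lambda$, with $\lambda$ unique up to a constant. The \emph{twist} of a neutral operator $A$ supported in that set is
\[
A(\theta)=\E^{\I Q(\lambda)}A\,\E^{-\I Q(\lambda)} .
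\]
It is $2\pi$-periodic in $\theta_1$ and $\theta_2$. Twisting preserves supports and norms, and it respects sums and products of operators supported in a common small set.

Consider $H=\sum_Zh_Z$, with $h_Z\in\cA_Z$ self-adjoint and neutral and $\diam Z\le L/32$. Put $J=\sum_Z\nm{h_Z}$ and $H(\theta)=\sum_Zh_Z(\theta)$. We call $H$ \emph{admissible} if, on some fixed eigenspace of $Q_\Lambda$, the lowest $D$ eigenvalues of $H(\theta)$ are separated from the others by at least $\gamma>0$ for all $\theta$. Let $P(\theta)$ be the corresponding projection of rank $D$. The Hall conductance, in units of $e^2/h$, is \cite{NTW,AS}
\begin{equation}\label{eq:sigma}
\sigma=\frac{\I}{2\pi D}\int_{[0,2\pi]^2}\tr\big(P[\partial_1P,\partial_2P]\big)\D\theta .
\end{equation}
The integer $D\sigma$ is the Chern number of $P$. We measure correlations by
\[
\Cor_\theta(X,Y)=\sup\big\{\nm{P(\theta)A(1-P(\theta))BP(\theta)}:\ A\in\cA_X,\ B\in\cA_Y,\ \nm A,\nm B\le1\big\}.
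\]
For $D=1$ the norm is $|\langle AB\rangle-\langle A\rangle\langle B\rangle|$. Finally, set
\[
\varepsilon(r)=\sup_\theta\ \max_{\dist(X,Y)\ge r}\Cor_\theta(X,Y).
\]

\section{A lower bound on correlations}\label{sec:lower}

In this section $H$ is admissible, $M=q\,d^{L^2}(1+J/\gamma)$, and $\varepsilon\in(0,1]$ is any upper bound for $\varepsilon(L/32)$. We write $A=B+O(\eta)$ if $\nm{A-B}\le M^C\eta$. In particular, this notation absorbs powers of $q$, of $L$ and of the total dimension.

\subsection{Preliminary results}

Let $S[a,b)$ be the strip $aL/32\le x_1<bL/32$. We use the half torus $\Gamma=S[0,16)$ and the neighbourhoods $R=S[-4,4)$ and $R'=S[12,20)$ of its two boundaries.

\begin{lemma}\label{lem:dressed}
Fix $\theta$ and let $P=P(\theta)$. There are neutral self-adjoint operators $K\in\cA_R$ and $K'\in\cA_{R'}$, even in the case of fermions, with norms at most $qL^2/4$ and
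\[
[Q_\Gamma-K-K',P]=O(\varepsilon^{1/16}).
\]
\end{lemma}

The lemma says that the charge of $\Gamma$ fluctuates only at the two boundaries. For $\varepsilon=0$ one can build $K$ from the support projection of a reduced density matrix. That projection is unstable, since the matrix may have arbitrarily small eigenvalues. We therefore regularize at a threshold $\tau$ and balance the two resulting errors, as is done for ill-conditioned least squares approximation in \cite{AH,AHP}.

\begin{proof}
Let $\cU_X$ be the orthogonal basis of $\cA_X$ formed by the products of generalized Pauli unitaries, or by the Majorana monomials for fermions. Let $\rho_X$ be the average of $UPU^*$ over $U\in\cU_{X^c}$. This is the Hilbert--Schmidt projection of $P$ onto $\cA_X$. It is positive semidefinite, neutral and even. For a threshold $\tau_X>0$, put
\[
E_X=\rho_X(\rho_X+\tau_X)^{-1}.
\]
Then $0\le E_X\le1$ and
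\begin{equation}\label{eq:E1}
\nm{(1-E_X)P}^2\le\tr\big((1-E_X)^2\rho_X\big)\le M\tau_X .
\end{equation}
If $\nm A\le1$ and $A$ is supported at distance at least $L/32$ from $X^c$, then $\nm{\rho_X(1-P)AP}\le\varepsilon$ by the definition of $\rho_X$. Hence
\begin{equation}\label{eq:E2}
E_XAP=PAP+O(\tau_X^{1/2}+\varepsilon/\tau_X).
\end{equation}

Let $Z=S[-1,1)$, $Z'=S[15,17)$ and $N=(Z\cup Z')^c$. Choose $\tau_R=\tau_{R'}=\varepsilon^{1/2}$ and $\tau_N=\varepsilon^{1/8}$. For $U\in\cU_Z$ and $U'\in\cU_{Z'}$, two applications of \eqref{eq:E2} and the correlation bound give
\[
E_RE_{R'}UU'P=E_RU\,E_{R'}U'P=PUPU'P+O(\varepsilon^{1/4})=PUU'P+O(\varepsilon^{1/4}).
\]
Multiplying on the right by $(UU')^*$ and averaging shows that $(E_RE_{R'}-P)\rho_N=O(\varepsilon^{1/4})$. Therefore
\begin{equation}\label{eq:E3}
(E_RE_{R'}-P)E_N=O(\varepsilon^{1/8}).
\end{equation}

Write $Q=Q_\Gamma$, and now take $U\in\cU_{N\cap\Gamma}$ and $U'\in\cU_{N\setminus\Gamma}$. Since $Q_\Lambda$ is constant on the range of $P$, we have $P[Q_\Lambda,U]P=0$, and so
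\[
\tr\big(\rho_N[Q,UU']\big)=\tr\big(P[Q_\Lambda,U](1-P)U'P\big)=O(\varepsilon).
\]
The products $UU'$ form an orthogonal basis of $\cA_N$, which contains $[Q,\rho_N]$. Thus $[Q,\rho_N]=O(\varepsilon)$, and $[Q,E_N]=O(\varepsilon/\tau_N)$ by the resolvent identity. With \eqref{eq:E1} we obtain $E_NQP=QP+O(\varepsilon^{1/16})$. Then \eqref{eq:E3} yields
\begin{equation}\label{eq:E4}
E_RE_{R'}QP=PQP+O(\varepsilon^{1/16}).
\end{equation}

Define $K=(1-E_R)Q_{\Gamma\cap R}+Q_{\Gamma\cap R}(1-E_R)$, and $K'$ in the same way with $R'$. The norm bound holds because $|\Gamma\cap R|=L^2/8$. Since $Q_{\Gamma\setminus R}$ commutes with $E_R$, \eqref{eq:E1} gives $KP=(1-E_R)QP+O(\varepsilon^{1/4})$, and similarly for $K'$. Moreover,
\[
(1-E_{R'})(1-E_R)QP=K(1-E_{R'})P+O(\varepsilon^{1/4})=O(\varepsilon^{1/4}).
\]
It follows that $(Q-K-K')P=E_RE_{R'}QP+O(\varepsilon^{1/4})$. By \eqref{eq:E4}, $(1-P)(Q-K-K')P=O(\varepsilon^{1/16})$. Together with its adjoint, this proves the claim.
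\end{proof}

We use $K$ to change the twist.

\begin{lemma}\label{lem:poly}
There is an operator-valued trigonometric polynomial $T$, of degree at most $2qL^2$ in each variable, such that $P(\theta)=T(\theta)+O(\varepsilon^{1/32})$ for all $\theta$.
\end{lemma}

\begin{proof}
Fix $\theta$, keep the notation above, and let $\bar Q=Q-K-K'$. Put
\[
U_t=\E^{\I tQ_{\Gamma\cap R}}\,\E^{-\I t(Q_{\Gamma\cap R}-K)}\in\cA_R ,
\]
and define $U'_t\in\cA_{R'}$ in the same way. Then $U_tU_t'=\E^{\I tQ}\E^{-\I t\bar Q}$.

If $Z$ misses $R$, then $U_t^*h_Z(\theta+te_1)U_t=h_Z(\theta)$. If $Z$ meets $R$, then it misses $R'$ and $h_Z(\theta+te_1)=\E^{\I tQ}h_Z(\theta)\E^{-\I tQ}$. In that case
\[
U_t^*h_Z(\theta+te_1)U_t=(U_tU_t')^*h_Z(\theta+te_1)U_tU'_t=\E^{\I t\bar Q}h_Z(\theta)\E^{-\I t\bar Q}.
\]
Let $\cE(\theta)=\tr P(\theta)H(\theta)$. Lemma~\ref{lem:dressed} now implies
\[
\tr\big(U_tPU_t^*H(\theta+te_1)\big)\le\cE(\theta)+|t|J\eta,\qquad\eta=M^C\varepsilon^{1/16}.
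\]
The projection $U_tPU_t^*$ has rank $D$ and lies in the same charge sector as $P$. Because of the gap, the left side is at least
\[
\cE(\theta+te_1)+\tfrac\gamma2\nm{U_tPU_t^*-P(\theta+te_1)}^2 .
\]
The same argument, started at $\theta+te_1$, shows that $\cE(\theta)\le\cE(\theta+te_1)+|t|J\eta$. Hence
\begin{equation}\label{eq:transport}
\nm{U_tPU_t^*-P(\theta+te_1)}\le(4|t|J\eta/\gamma)^{1/2},\qquad t\in\bbR .
\end{equation}

The function $t\mapsto U_tPU_t^*$ is a finite sum of exponentials with frequencies in $[-n,n]$, where $n=qL^2$. Fix a Schwartz function $w$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$, and let $w_n(t)=nw(nt)$. Then $\int w_n(t)U_tPU_t^*\D t=P$, and \eqref{eq:transport} gives
\[
P(\theta)=\int w_n(t)P(\theta+te_1)\D t+O(\varepsilon^{1/32})
\]
uniformly in $\theta$. The same holds in the direction $e_2$. We may therefore take
\[
T(\theta)=\iint w_n(s)w_n(t)P(\theta_1+s,\theta_2+t)\D s\D t .\qedhere
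\]
\end{proof}

\begin{lemma}\label{lem:growth}
Let $P(\theta)$ be a smooth periodic family of orthogonal projection matrices of rank $D$, with $\sigma\ne0$ in \eqref{eq:sigma}. Let $T$ be a trigonometric polynomial of degree at most $n\ge1$ in each variable, with $\nm{T-P}\le\delta$ on $\bbR^2$. Then
\[
\delta\ge\exp\big(-8-64\pi n^2/|\sigma|\big).
\]
\end{lemma}

The case $\delta=0$ is the algebraic obstruction used in \cite{CMST,BK,KF}. The quantitative form relies on the classical relation between the growth of a holomorphic bundle and its Chern classes; see \cite{CG}.

\begin{proof}
It suffices to treat $0<\delta<1/32$. Define $b>0$ by $32\delta\E^{4nb}=1$, and consider $z=\theta+\I y$ with Euclidean norm $|y|\le b$. By the maximum principle, a trigonometric polynomial of degree $m$ is bounded there by $\E^{2mb}$ times its supremum on $\bbR^2$. Since $\nm{T^2-T}\le4\delta$ on $\bbR^2$, we have $\nm{T^2-T}\le1/8$ and $\nm T\le2\E^{2nb}$ in this tube. Thus
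\[
F=\tfrac12+(T-\tfrac12)\big(1+4(T^2-T)\big)^{-1/2}
\]
is a periodic holomorphic idempotent with $\nm F\le\E^{2nb+2}$. Applying the same formula to $P+s(T-P)$, $0\le s\le1$, connects $F$ to $P$ on $\bbR^2$. So $F$ has rank $D$, and its range has Chern number $D\sigma$ on each torus $y=\text{const}$.

Locally, the $D$th exterior power of $F$ equals $vw^{\mathsf T}$, with holomorphic vectors satisfying $w^{\mathsf T}v=1$. The function $u=\log|v|^2+\log|w|^2$ is globally defined, and $0\le u\le4D(nb+1)$. The matrix $g_{\mu\nu}=\partial_{z_\mu}\partial_{\bar z_\nu}\log|v|^2$ is globally defined and positive semidefinite, and so is its analogue for $w$. The form $\frac{\I}{2\pi}\partial\bar\partial\log|v|^2$ represents the first Chern class up to sign. Restricting it to a torus gives
\[
\Big|\int_{[0,2\pi]^2}\operatorname{Im}g_{12}(\theta+\I y)\D\theta\Big|=\pi D|\sigma| .
\]
The Laplacian of $u$ in all four real variables is at least $4(g_{11}+g_{22})\ge8|g_{12}|$. Hence $I(y)=\int u(\theta+\I y)\D\theta$ satisfies $\Delta I\ge8\pi D|\sigma|$, so that $I(y)-2\pi D|\sigma||y|^2$ is subharmonic. As $I(0)\ge0$,
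\[
2\pi D|\sigma|b^2\le\max_{|y|=b}I(y)\le16\pi^2D(nb+1).
\]
Consequently $nb\le\max\{1,16\pi n^2/|\sigma|\}$, and the result follows from $\delta=\E^{-4nb}/32$.
\end{proof}

\subsection{The limiting rate}

\begin{theorem}\label{thm:lower}
If $H$ is admissible and $\sigma\ne0$, then
\[
\varepsilon(L/32)\ \ge\ \big(q\,d^{L^2}(1+J/\gamma)\big)^{-C}\exp\big(-Cq^2L^4/|\sigma|\big).
\]
\end{theorem}

To interpret this, consider a sequence of systems with $L\to\infty$, with fixed $d$, $q$ and $\sigma\neq0$, and with $\log(1+J/\gamma)=o(L^4)$. The prefactor is then negligible. If
\[
\Cor_\theta(X,Y)\le \mathrm{const}\cdot|X||Y|\exp\big(-a\dist(X,Y)^4\big)
\]
uniformly in $L$ and $\theta$, it follows that $a\le Cq^2/|\sigma|$. In particular, such a bound can hold for every $a$ only if $\sigma=0$.

\begin{proof}
Apply Lemma~\ref{lem:growth} to the polynomial of Lemma~\ref{lem:poly}. This gives
\[
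M^C\varepsilon^{1/32}\ge\exp(-8-256\pi q^2L^4/|\sigma|)
\]
for every $\varepsilon\in(0,1]$ with $\varepsilon\ge\varepsilon(L/32)$.
\end{proof}

\section{A rotor state with Gaussian tails}\label{sec:rotor}

We now allow infinite-dimensional sites, which we call \emph{cells}, on a torus $(\bbZ/\ell\bbZ)^2$ with $\ell\ge32$. Neutral operators and twists are defined as before. A \emph{gate} is a local unitary, and $\equiv$ denotes congruence modulo $2\pi$.

\subsection{Definition and Hall conductance}

Let $\cK=L^2[0,1)\otimes(L^2[0,2\pi)\oplus\bbC)$, with variables $s\in[0,1)$ and $t\in[0,2\pi)$. Define
\[
|0\rangle=1\otimes(0\oplus1),\qquad u(y)=\E^{\I sy}\otimes\pi^{-1/4}\E^{-(y-t)^2/2}.
\]
The vector $u(y)$ is entire in $y$ and orthogonal to $|0\rangle$, and
\begin{equation}\label{eq:ubound}
\nm{u(y)}\le C\exp\big(-(\operatorname{Re}y)^2/4+(\operatorname{Im}y)^2\big).
\end{equation}
For real $\alpha$, the functions $\E^{\I sy}$ with $y\equiv\alpha$ form an orthonormal basis of $L^2[0,1)$. Let $Y(\alpha)$ be the self-adjoint operator on this factor of $\cK$ that multiplies $\E^{\I sy}$ by $y$. The sum
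\[
\chi(\alpha)=\sum_{y\equiv\alpha}u(y)
\]
has orthogonal terms, so that $\nm{\chi(\alpha)}^2=\pi^{-1/2}\int_\bbR\E^{-t^2}\D t=1$ for every $\alpha$. Let $V(\alpha)$ be the unitary involution that exchanges $|0\rangle$ with $\chi(\alpha)$ and fixes their orthogonal complement. Both $Y$ and $V$ are $2\pi$-periodic.

A cell has Hilbert space $\cC=L^2(\bbR/2\pi\bbZ)\otimes\cK^{\otimes3}$, angle $\phi$ and charge $-\I\partial_\phi$. Its \emph{vacuum} is the constant function tensored with $|0\rangle^{\otimes3}$. Let $\Omega$ be the product of the vacua and $\omega_x$ the vacuum projection of the cell $x$. Two of the copies of $\cK$ at $x$ belong to the edges from $x$ to $x+e_\mu$. The third is reserved for \S\ref{ss:refine}.

For functions on the edges, put $\curl y=\nabla_1y_2-\nabla_2y_1$ and
\[
a\wedge y=\sum_x\big(a_1(x)y_2(x+e_1)-a_2(x)y_1(x+e_2)\big).
\]
Summation by parts gives
\begin{equation}\label{eq:parts}
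\nabla f\wedge y=-\sum_xf(x)\curl y(x),\qquad a\wedge\nabla f=\sum_xf(x+e_1+e_2)\curl a(x).
\end{equation}
Given a real $a$ with $\curl a=0$, let $y_\mu(x)=Y(\nabla_\mu\phi(x)+a_\mu(x))$ act on the corresponding edge. These operators commute with each other and with the angles. The vorticity $m=\curl y/2\pi$ has integer spectrum, so we can define
\begin{equation}\label{eq:W}
W_a=\exp\Big(\I\sum_x\phi(x)m(x)-\frac{\I}{2\pi}\,a\wedge y\Big)\prod_{x,\mu}V\big(\nabla_\mu\phi(x)+a_\mu(x)\big).
\end{equation}
The first factor attaches charge to vortices, as in \cite{GM,DW,TPF}. We set
\[
\Psi(\theta)=W_{a^\theta}\Omega,\qquad\Psi=\Psi(0),\qquad p_x=W_0\omega_xW_0^* .
\]

\begin{lemma}\label{lem:rotor}
Conjugation by $W_a$ or $W_a^*$ enlarges supports by at most $2$, and $W_0$ is neutral. Moreover:
\begin{enumerate}
\item $p_x(\theta)=W_{a^\theta}\omega_xW_{a^\theta}^*$. These projections commute, and their product projects onto $\Psi(\theta)$.
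\item If $A$ is neutral and has support of diameter at most $\ell/8$, then $\langle\Psi(\theta),A(\theta)\Psi(\theta)\rangle$ does not depend on $\theta$.
\item $\Psi(\theta)$ is continuous, with $\Psi(\theta+2\pi e_1)=\E^{-\I\theta_2}\Psi(\theta)$ and $\Psi(\theta+2\pi e_2)=\E^{\I\theta_1}\Psi(\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two factors in \eqref{eq:W} are products of commuting gates, supported on plaquettes and on edges respectively. Each gate depends on $a$ only within its own plaquette or edge. This proves the first assertion.

Conjugation by $\E^{\I Q(\lambda)}$ replaces $\phi$ by $\phi+\lambda$. By the first identity in \eqref{eq:parts},
\[
\E^{\I Q(\lambda)}W_a\E^{-\I Q(\lambda)}=W_{a+\nabla\lambda}.
\]
Taking $\lambda$ constant shows that $W_0$ is neutral. In (1) and (2), only the gates in a small set contribute. There $a^\theta=\nabla\lambda$, so we may replace $W_{a^\theta}$ by $\E^{\I Q(\lambda)}W_0\E^{-\I Q(\lambda)}$. Both claims follow, since the vacuum has charge zero in every cell.

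Continuity follows by expanding each $\chi$ and using \eqref{eq:ubound}. If $a$ is increased by $2\pi l$, with $l$ integer-valued and $\curl l=0$, then $y$ and $V$ do not change and $W_a$ is multiplied by $\E^{-\I\,l\wedge y}$. Choosing real representatives of the angles, \eqref{eq:parts} gives $l\wedge y\equiv l\wedge(\nabla\phi+a)=l\wedge a$. Since $a^{\theta'}\wedge a^\theta=\theta_1'\theta_2-\theta_2'\theta_1$, we obtain (3).
\end{proof}

We will also use the following elementary identity. If $W$ is unitary and $W^*AW$ is supported in $I$, then
\begin{equation}\label{eq:scalar}
pAp=\langle W\Omega,AW\Omega\rangle\,p\qquad\text{for}\qquad p=W\Big(\prod_{x\in I}\omega_x\Big)W^* .
\end{equation}

\subsection{Refinement of the lattice}\label{ss:refine}

Take a coarse torus of side $\ell$ and a fine torus of side $2\ell$, each with its own cells, and let $a=0$. Primes indicate coarse objects. The \emph{parent} of a fine cell $x$ is the coarse cell $\bar x=\lfloor x/2\rfloor$, which we regard as adjacent to $x$. The edge joining them uses the third copy of $\cK$ at $x$. Define
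\[
\tilde\phi(x)=\phi'(\bar x),\qquad
\tilde y_\mu(x)=\begin{cases}y'_\mu(\bar x),&x_\mu\text{ odd},\\0,&x_\mu\text{ even},\end{cases}\qquad
z(x)=Y\big(\phi(x)-\tilde\phi(x)\big).
\]
Then $\tilde y\equiv\nabla\tilde\phi$, so $\kappa=(y-\tilde y-\nabla z)/2\pi$ has integer spectrum. Put
\[
f_x=z(x)m(x)-\tilde y_1(x)\kappa_2(x+e_1)+\tilde y_2(x)\kappa_1(x+e_2).
\]
Consider the circuit with the following three stages.
\begin{enumerate}
\item Apply $V(\nabla_\mu\phi(x))$ on all fine edges and $V(\phi(x)-\tilde\phi(x))$ on all parent edges.
\item Apply $\E^{\I f_x}$ for all fine cells $x$.
\item Apply $V(\nabla_\mu\phi')$ on all coarse edges and $V(\phi(x)-\tilde\phi(x))$ on all parent edges.
\end{enumerate}
Every gate has bounded range and is neutral, as it depends only on differences of angles. The gates of one stage commute. Starting from $\Omega\otimes\Psi'$, we call a state \emph{intermediate} if it results from all gates before some stage and any subset of the gates of that stage.

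\begin{lemma}\label{lem:refine}
The circuit maps $\Omega\otimes\Psi'$ to $\Psi\otimes\Omega'$. Each intermediate state equals $W(\Omega\otimes\Omega')$ for a neutral unitary $W$ such that conjugation by $W$ or $W^*$ enlarges supports by at most $C$.
\end{lemma}

\begin{proof}
The quantity $\tilde m(x)=\curl\tilde y(x)/2\pi$ equals $m'(\bar x)$ if both coordinates of $x$ are odd, and vanishes otherwise. Also $\curl\kappa=m-\tilde m$. By \eqref{eq:parts} and the integrality of $m$ and $\kappa$,
\[
\sum\phi m-\sum\phi'm'=\sum(\phi-\tilde\phi)m-\nabla\tilde\phi\wedge\kappa\equiv\sum zm-\tilde y\wedge\kappa=\sum_xf_x .
\]
The gates of the first stage commute with $\exp(\I\sum\phi'm')$. The second stage turns this factor into $\exp(\I\sum\phi m)$. The gates of the third stage commute with the latter, and they return the coarse and parent edges to $|0\rangle$ because $V^2=1$. At each step the state is obtained from the vacuum by a product of gates $V$ followed by a neutral product of commuting local phases. This defines $W$.
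\end{proof}

\subsection{Finite-dimensional approximation of a cell}

To obtain conductance $2j$ we use $j$ copies of the construction. A cell is then $\cC^{\otimes j}$, and its charge is the sum over the copies.

\begin{lemma}\label{lem:tails}
For all integers $j,N\ge1$ there is a subspace $\cC_N\subset\cC^{\otimes j}$ of dimension at most $(CN^7)^j$, containing the vacuum and spanned by charge eigenvectors with charges in $[-N,N]$, with the following property. For every intermediate state $\Phi$ and every cell, the component of $\Phi^{\otimes j}$ orthogonal to $\cC_N$ in that cell has norm at most
\[
\delta(N)=C^j\exp(-cN^2/j).
\]
\end{lemma}

This is where the Gaussian in $u$ is needed. It makes the state an entire function of order two in each angle.

\begin{proof}
Let $S$ be the set of edges that are not in the state $|0\rangle$. Omitting the other edges, we can write $\Phi$ as a function of all the angles:
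\[
\Phi=\sum_{(y_e)}\exp\Big(\I\sum_v\phi(v)b_v(y)\Big)\bigotimes_{e\in S}u(y_e).
\]
Here $v$ runs over the fine and coarse cells, and $y_e$ over the reals congruent to the angle difference along $e$. By the congruences in the preceding proof, which hold term by term, $b_v$ is a signed sum of boundedly many of the integers $m$, $m'$ and $\kappa$ near $v$. These integers do not change when one angle is shifted and the adjacent $y_e$ are shifted with it.

Fix $v$. Let $S_v\subset S$ consist of the edges adjacent to $v$ and those on which $b_v$ depends. Then $|S_v|\le C$ and $|b_v|\le C\sum_{e\in S_v}|y_e|$. Summing first over the other edges, we find for fixed angles that
\[
\E^{\I tQ_v}\Phi=\sum_{(y_e)_{e\in S_v}}\E^{\I tb_v(y)}\bigotimes_{e\in S_v}u(y_e+s_et)\otimes\xi_y ,\qquad s_e\in\{0,\pm1\}.
\]
The vectors $\xi_y$ do not depend on $t$, and they have norm one by orthogonality. By \eqref{eq:ubound}, the right side is entire in $t$, with norm at most $C\E^{C|t|^2}$ uniformly in the angles. Hence $\nm{\E^{tQ_v}\Phi}\le C\E^{Ct^2}$ for real $t$. For $j$ copies the bound is $C^j\E^{Cjt^2}$. By Chebyshev's inequality, restricting the charge of the cell to $[-N,N]$ causes an error of at most $C^j\E^{-cN^2/j}$. Restricting the charge of a single copy to $[-N,N]$ causes an error of at most $C\E^{-cN^2}$.

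Let $\cK_N$ be spanned by $|0\rangle$ and the first $9N^2$ Taylor coefficients of $u$ at $0$. Cauchy's estimate on the circle $|y|=\E N$ gives $\dist(u(y),\cK_N)\le C\E^{-N^2}$ for $|y|\le N$. Using \eqref{eq:ubound} for $|y|>N$, we get
\[
\dist(u(y),\cK_N)\le C\E^{-(N^2+y^2)/8},\qquad y\in\bbR .
\]
For $e\in S$ we have, as above, $\Phi=\sum_{y_e}u(y_e)\otimes\xi_{y_e}$ with unit vectors $\xi_{y_e}$. Restricting this edge to $\cK_N$ thus causes an error of at most $C\E^{-N^2/8}$. For the remaining edges there is no error.

The projections describing all these restrictions commute. We let $\cC_N$ be the range of their product. Its dimension is at most $(2N+1)^j(9N^2+1)^{3j}$, and adding the errors completes the proof.
\end{proof}

\section{Reduction to spin one}\label{sec:spin}

Fix $j\ge1$, and let $C_j$ denote constants depending only on $j$. Let $L$ be a power of two. We temporarily give each site of $\Lambda$ a separable Hilbert space $\cS$ in which every integer charge has infinite multiplicity. In $\cS$ we single out a spin-one subspace $\bbC^3$ with charges $-1,0,1$. Its vector of charge zero is the vacuum. Let $\Pi_Z$ project onto the spin-one subspaces of the sites in $Z$, and let $\Pi=\Pi_\Lambda$.

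For $k\ge2$, let $\Lambda_k$ be the torus of side $L/2^k$. To $x\in\Lambda_k$ we associate the \emph{block} $2^kx+[0,2^k)^2\subset\Lambda$. Let $B_k(x)$ be the set of sites in this block whose first coordinate has the same parity as $k$. It has $4N_k$ sites, where $N_k=4^k/8$.

For $4N$ spins one, every charge in $[-N,N]$ has multiplicity at least $3^N$. Indeed, one can fix the charge on $N$ spins and put each of $N$ further pairs in one of three states of charge zero. Choose $k_0=k_0(j)\ge 2$ such that $3^{N_k}\ge\dim\cC_{N_k}$ for all $k\ge k_0$. For these $k$ there is a charge-preserving unitary
\[
\cC^{\otimes j}\to\cS^{\otimes B_k(x)}
\]
that sends vacuum to vacuum and maps $\cC_{N_k}$ into the spin-one subspace. We use it to regard $B_k(x)$ as a cell. The cells of two consecutive levels $k$ and $k+1$ then partition $\Lambda$. Twists on $\Lambda_k$ and on $\Lambda$ agree, since $a^\theta$ vanishes inside each block.

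Let $\Psi_k(\theta)$ be the state $\Psi(\theta)^{\otimes j}$ on the cells of level $k$, with all other sites in the vacuum, and let $\Psi_k=\Psi_k(0)$. Let $p_{k,x}$ be $p_x^{\otimes j}$ times the vacuum projection on the other half of the block $x$. Then $\prod_xp_{k,x}(\theta)$ projects onto $\Psi_k(\theta)$. The circuit of Lemma~\ref{lem:refine}, with each gate replaced by its $j$th tensor power, maps $\Psi_{k+1}$ to $\Psi_k$. The truncation error at level $k$ is
\[
\delta_k=\delta(N_k)\le C^j\exp(-c\,2^{4k}/j),\qquad\text{and}\qquad\sum_{l\ge k}\delta_l\le C_j\delta_k .
\]

The top level $k_1$ is defined by $L=2^{k_1}\ell_*$, where $\ell_*$ is an absolute power of two. All local operators below have supports of diameter at most $C2^{k_1}$. We choose $\ell_*$ so large that this is at most $L/32$, and we assume $k_1\ge k_0$.

\subsection{Preliminary results}

\begin{lemma}\label{lem:gates}
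Let $Z\subset\Lambda$.
\begin{enumerate}
\item Let $G$ be a neutral unitary supported in $Z$, and let $\Phi$ satisfy $\nm{(1-\Pi_Z)\Phi}\le\delta$ and $\nm{(1-\Pi_Z)G\Phi}\le\delta$. There is a neutral unitary $\tilde G$, supported in $Z$ and commuting with $\Pi_Z$, such that $\nm{(\tilde G-G)\Phi}\le6\delta$.
\item Let $F$ be a neutral unitary and $p$ a neutral projection, both supported in $Z$. There is a neutral unitary $R$ supported in $Z$ with $Rp=Fp$ and $\nm{R-1}\le8\nm{(F-1)p}$.
\end{enumerate}
\end{lemma}

The first part keeps a gate within the spin-one space. The second turns an error that is small on a subspace into one that is small in norm, which we need in order to control the Hamiltonian.

\begin{proof}
(1) The spin-one space of $Z$ is finite-dimensional. Take a polar decomposition $\Pi_ZG\Pi_Z=\tilde GT$ in each of its charge sectors, with $\tilde G$ unitary, and extend $\tilde G$ by the identity. Since $0\le T\le\Pi_Z$, we have $(\Pi_Z-T)^2\le\Pi_Z-T^2$. Hence
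\[
\nm{(\Pi_Z-T)\Phi}\le\nm{(1-\Pi_Z)G\Pi_Z\Phi}\le2\delta .
\]
Now $(\tilde G-G)\Pi_Z=\tilde G(\Pi_Z-T)-(1-\Pi_Z)G\Pi_Z$, so $\nm{(\tilde G-G)\Pi_Z\Phi}\le4\delta$. The component $(1-\Pi_Z)\Phi$ contributes at most $2\delta$.

(2) Let $\eta=\nm{(F-1)p}$. If $\eta>1/4$, take $R=F$. Otherwise let $X=Fp+(1-FpF^*)(1-p)$. Then $\nm{X-1}\le2\eta$ and $X^*Xp=p$. The unitary $R=X|X|^{-1}$ satisfies $Rp=Fp$ and $\nm{R-1}\le4\eta$.
\end{proof}

The twist of a circuit of neutral gates is defined gate by gate.

\begin{lemma}\label{lem:circuit}
For $k_0\le k<k_1$ there are circuits $\cG_k$, each made of at most $C$ layers of disjoint neutral gates that have diameter at most $C2^k$ and commute with $\Pi$, with the following property. For $k_0\le k\le k_1$ put
\[
\psi_k(\theta)=\cG_k(\theta)\cdots\cG_{k_1-1}(\theta)\Psi_{k_1}(\theta).
\]
Then for $x\in\Lambda_k$ there are projections
\begin{equation}\label{eq:phat}
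\hat p_{k,x}=p_{k,x}+\sum_{l=k}^{k_1-1}h_{k,x,l},\qquad\nm{h_{k,x,l}}\le C\delta_l ,
\end{equation}
with $h_{k,x,l}$ neutral, self-adjoint and supported within distance $C2^l$ of the block $x$, such that for every $\theta$ the $\hat p_{k,x}(\theta)$ commute and their product projects onto $\psi_k(\theta)$.
\end{lemma}

\begin{proof}
Consider the exact circuit from $\Psi_{l+1}$ to $\Psi_l$. Split each stage into a bounded number of layers, so that the gates of a layer are separated by a large absolute multiple of $2^l$. Let a layer map $\Phi$ to $\Phi'$, and let $G$ be one of its gates. Both $\Phi$ and $G\Phi$ are tensor powers of intermediate states. Lemmas~\ref{lem:tails} and \ref{lem:gates}(1) give a gate $\tilde G$ commuting with $\Pi$ such that $F=\tilde GG^*$ satisfies
\[
\nm{(F-1)\Phi'}=\nm{(\tilde G-G)\Phi}\le C\delta_l .
\]
The gates $\tilde G$ make up $\cG_l$.

Apply \eqref{eq:scalar} to $(F-1)^*(F-1)$, with the unitary $W$ that Lemma~\ref{lem:refine} provides for $\Phi'$. We obtain a neutral projection $p$, supported within distance $C2^l$ of $G$, with $p\Phi'=\Phi'$ and $\nm{(F-1)p}\le C\delta_l$. Lemma~\ref{lem:gates}(2) yields $R$ with $Rp=Fp$ and $\nm{R-1}\le C\delta_l$. The supports belonging to different gates of the layer are disjoint, so
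\[
\Big(\prod\tilde G\Big)\Phi=\Big(\prod Fp\Big)\Phi'=\Big(\prod R\Big)\Phi' .
\]
Thus a truncated layer acts on the exact input as the exact layer followed by a layer of corrections $R$. We use this for each layer in turn, starting at the top, and move later truncated layers past earlier corrections by conjugation. By induction,
\begin{equation}\label{eq:R}
\psi_k(0)=\cR\Psi_k ,
\end{equation}
where $\cR$ is the product of the correction layers, each conjugated by all later truncated layers, with the finest on the right.

Conjugation by the later layers enlarges a support at level $l$ by at most $C\sum_{i\le l}2^i\le C2^l$. So level $l$ contributes at most $C$ layers to $\cR$. Each consists of commuting neutral gates that have diameter at most $C2^l$ and are within $C\delta_l$ of the identity. At most $C$ of them meet any ball of radius $2^l$.

Let $\hat p_{k,x}=\cR p_{k,x}\cR^*$. We carry out this conjugation one level at a time, the finest first, and let $h_{k,x,l}$ be the change at level $l$. At that point the support has diameter at most $C2^l$, so at most $C$ gates contribute. This proves \eqref{eq:phat}.

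These conjugations take place within a small set. Therefore $\hat p_{k,x}(\theta)=\cR(\theta)p_{k,x}(\theta)\cR(\theta)^*$, and these projections commute and have a product of rank one. Similarly, with $\cG=\cG_k\cdots\cG_{k_1-1}$ and $A=\cG^*\hat p_{k,x}\cG$,
\[
\langle\psi_k(\theta),\hat p_{k,x}(\theta)\psi_k(\theta)\rangle=\langle\Psi_{k_1}(\theta),A(\theta)\Psi_{k_1}(\theta)\rangle .
\]
Taking the vacuum expectation outside the cells of level $k_1$ commutes with twisting. By Lemma~\ref{lem:rotor}(2), the right side is therefore independent of $\theta$. By \eqref{eq:R} it equals $1$. Hence $\psi_k(\theta)$ spans the range of the product.
\end{proof}

\subsection{Hamiltonians with optimal decay}

\begin{theorem}\label{thm:upper}
Let $j\ge1$. For every sufficiently large power of two $L$, there is an admissible Hamiltonian on $\Lambda$, with one spin one per site and $Q_x=S^z_x$, such that:
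\begin{enumerate}
\item For all $x\in\Lambda$ and $r\ge0$,
\[
\sum_{Z\ni x,\ \diam Z\ge r}\nm{h_Z}\le C_j\exp(-cr^4/j).
\]
\item For all $\theta$, $H(\theta)$ has a unique ground state and a gap of at least $1/2$ on the full Hilbert space. The Hall conductance is $\sigma=2j$.
\item For all $\theta$ and all $X,Y\subset\Lambda$,
\[
\Cor_\theta(X,Y)\le C_j|X|\exp\big(-c\dist(X,Y)^4/j\big).
\]
\end{enumerate}
\end{theorem}

The constants do not depend on $L$, and a reflection of the lattice gives $\sigma=-2j$. By (1) we have $J\le C_jL^2$. Theorem~\ref{thm:lower} and (3) thus show that, for large $L$, these systems satisfy
\[
c\,\frac{L^4}{|\sigma|}\le\log\frac1{\varepsilon(L/32)}\le C\,\frac{L^4}{|\sigma|}.
\]
The rates in the two theorems therefore agree up to an absolute constant.

\begin{proof}
Write $\psi(\theta)=\psi_{k_0}(\theta)$ and
\[
\hat H=\sum_{x\in\Lambda_{k_0}}(1-\hat p_{k_0,x}),
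\]
expanded into local terms by \eqref{eq:phat}. Let $H$ be the compression $\Pi\hat H\Pi$ to the spin-one space. Compression does not increase supports or norms. It preserves neutrality and commutes with twisting. A site belongs to at most $C4^l$ of the terms $h_{k_0,x,l}$, and the terms $1-p_{k_0,x}$ have diameter at most $C_j$. This proves (1).

By Lemma~\ref{lem:circuit},
\[
\hat H(\theta)\psi(\theta)=0,\qquad 1-|\psi(\theta)\rangle\langle\psi(\theta)|\le\hat H(\theta)\le L^2 .
\]
The circuits commute with $\Pi$. Applying Lemmas~\ref{lem:rotor}(2) and \ref{lem:tails} to each cell of the top level gives
\[
\nm{(1-\Pi)\psi(\theta)}=\nm{(1-\Pi)\Psi_{k_1}(\theta)}\le\eta:=\ell_*^2\delta_{k_1}\le C_j\E^{-cL^4/j}.
\]
Let $\xi$ be the normalization of $\Pi\psi(\theta)$. For large $L$ we then have $H(\theta)\ge1-|\xi\rangle\langle\xi|$ and $\langle\xi,H(\theta)\xi\rangle\le2L^2\eta^2\le1/2$. So the lowest eigenvalue is at most $1/2$ and the second is at least $1$. The same inequalities show that the ground state projection satisfies
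\begin{equation}\label{eq:close}
\big\|P(\theta)-|\psi(\theta)\rangle\langle\psi(\theta)|\big\|\le CL\eta<1 .
\end{equation}
In particular the ground state has total charge zero, and $H$ is admissible.

The twisted circuits are periodic and strongly continuous. By \eqref{eq:close} and Lemma~\ref{lem:rotor}(3), $P(\theta)\psi(\theta)$ is a continuous nonvanishing section of the ground state bundle over $\bbR^2$. Under the two shifts by $2\pi$ it acquires the factors $\E^{-\I j\theta_2}$ and $\E^{\I j\theta_1}$. By approximation there is a smooth normalized section $s$ with the same factors. Stokes' theorem on $[0,2\pi]^2$ gives
\[
\sigma=\frac{\I}{2\pi}\oint\langle s,\mathrm ds\rangle=\frac{\I}{2\pi}(-2\pi\I j-2\pi\I j)=2j .
\]
This proves (2).

For (3), let $r=\dist(X,Y)$. Since $r\le L$, \eqref{eq:close} allows us to replace the ground state by $\psi(\theta)$. We extend observables to the larger site spaces with the same support and norm. Let $C_0$ be a large absolute constant. If $r<C_02^{k_0}$, the claim holds by the choice of $C_j$. Otherwise take the largest $k\le k_1$ with $C_02^k\le r$, so that $2^k\ge cr$. Write
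\[
\psi(\theta)=\cG\psi_k(\theta),\qquad\cG=\cG_{k_0}(\theta)\cdots\cG_{k-1}(\theta).
\]
For $A\in\cA_X$ and $B\in\cA_Y$ of norm at most one, the operators $A'=\cG^*A\cG$ and $B'=\cG^*B\cG$ are supported within distance $C2^k$ of $X$ and $Y$ respectively.

Let $I\subset\Lambda_k$ consist of the blocks within distance $2$, in $\Lambda_k$, of a block meeting the support of $A'$. Put $p=\prod_{x\in I}p_{k,x}(\theta)$. Then $|I|\le C|X|$, and $p$ commutes with $B'$ if $C_0$ is large. By \eqref{eq:scalar} and Lemma~\ref{lem:rotor}(1), $pA'p=\alpha p$ for a scalar $\alpha$ with $|\alpha|\le1$. By Lemma~\ref{lem:circuit},
\[
\zeta:=\nm{(1-p)\psi_k(\theta)}\le C|X|\sum_{l\ge k}\delta_l\le C_j|X|\delta_k .
\]
Take expectations in $\psi_k(\theta)$. Inserting $p$ on both sides and using $pA'B'p=\alpha pB'$, we find
\[
|\langle A'B'\rangle-\alpha\langle B'\rangle|\le3\zeta,\qquad|\langle A'\rangle-\alpha|\le3\zeta .
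\]
The connected correlation is therefore at most $6\zeta\le C_j|X|\exp(-cr^4/j)$.
\end{proof}

\section{Concluding remarks}

On a lattice with finite-dimensional sites, the fastest decay of correlations compatible with a Hall conductance $\sigma\ne0$ is $\exp(-\Theta(r^4/|\sigma|))$, in the following sense: the obstruction holds for all $\sigma\neq0$, and it is attained for all even $\sigma$.

Several questions remain. Our Hamiltonians have tails and are not translation invariant, and we do not know the optimal rate when either a fixed finite range or translation invariance is imposed. The lower bound involves the supremum over twists, and it would be useful to have it for a single state on the infinite plane. Finally, we have not constructed examples with odd or fractional conductance.

\end{document}
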